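# Contact homeomorphisms without Hamiltonians: approximation, simplicity and local contractibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Müller and Spaeth proved that their group of contact homeomorphisms is the same whether the approximating Hamiltonians converge in the $L^{(1,\infty)}$-norm or in the $L^\infty$-norm. We prove that the group is still the same when nothing at all is assumed about the Hamiltonians. Moreover, each of its elements is generated by a continuous Hamiltonian that is smooth in time. We also prove that this group is simple, answering a question of Oh. Finally, the $C^0$-closure of the contactomorphism group is locally contractible, and its identity component is simple. These results hold on every closed connected cooriented contact manifold.

## 1. Introduction

Let $(M^{2n+1},\xi=\ker\alpha)$, $n\ge1$, be closed and connected, with a Riemannian distance $d$. Let $\mathrm{Cont}$ be the group of smooth diffeomorphisms $\phi$ with $\phi^*\alpha=e^{h_\phi}\alpha$ for some function $h_\phi$, the *conformal factor*. Let $\mathrm{Cont}_0$ be its identity component in the $C^\infty$-topology. Bars denote $C^0$-closures in $\mathrm{Homeo}(M)$. Isotopies start at the identity.

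We recall the definitions of [MS1, MS2]. The group $\mathrm{Aut}(M,\xi)$ consists of the homeomorphisms $\phi$ that are uniform limits of contactomorphisms whose conformal factors converge uniformly. The limit $h_\phi$ depends only on $\phi$ [MS1].

A *topological contact dynamical system* $(\Phi,H,h)$ is a limit of smooth contact isotopies $\Phi_i$, with Hamiltonians $H_i$ and conformal factors $h_i$, in the following sense:

1. $\Phi_i$ converges uniformly to the isotopy of homeomorphisms $\Phi=(\phi_t)$;
2. $h_i\to h$ uniformly;
3. $\|H_i-H\|_{(1,\infty)}\to0$.

The norm in (3) is equivalent to $\int_0^1\max_M|H_t|\,dt$. The system is *continuous* if $H_i\to H$ uniformly. The time-one maps of topological contact dynamical systems form the group $\mathrm{Homeo}(M,\xi)$ of *contact homeomorphisms*. We write $\bar d$ for the uniform distance between maps plus the uniform distance between their inverses, maximized over time for isotopies.

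### Previously known results

The Main Lemma of Müller and Spaeth [MS2, Lemma 5.5] approximates every topological contact dynamical system, in the sense of (1)–(3), by continuous ones with the same time-one map. These are smooth for $t<1$. Hence the two kinds of systems have the same time-one maps [MS2, Theorem 5.4]. This is the contact analogue of a theorem of Müller [Mü]. I know of no later weakening of hypothesis (3).

Simplicity is known for identity components of groups of *differentiable* contactomorphisms. It is due to Rybicki [Ry] in class $C^\infty$, to Tsuboi [Ts2] in class $C^r$ for $1\le r<n+\frac32$, and to Oh [Oh] for the remaining integers $r\geq1$. Oh asks whether the Müller–Spaeth group is perfect or simple [Oh, §1.3.2]; he denotes it by $\mathrm{Hameo}(M,\xi)$.

Serraille and Stojisavljević [SS, §1.3] raise the problem of extending the fragmentation lemma to $\overline{\mathrm{Cont}_0}$. Hedicke and Shelukhin [HS] bound the contact Hofer norm along $C^0$-small isotopies. They ask whether the contactomorphism group is locally path-connected in the $C^0$-topology [HS, Question 4.2].

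### New results

Let $\mathcal P$ be the group of isotopies that are limits of smooth contact isotopies in the sense of **(1) and (2) only**. The Hamiltonians $H_i$ need not converge or be bounded.

**Theorem A.** *Let $\Phi\in\mathcal P$ have conformal factor $h$, and let $\varepsilon>0$. There is a continuous contact dynamical system $(\Phi_F,F,f)$ with*
$$\phi_F^1=\phi_1,\qquad \bar d(\Phi_F,\Phi)<\varepsilon,\qquad \max|f-h|<\varepsilon,$$
*whose Hamiltonian is a finite sum*
$$F(t,x)=\sum_j\chi_j(t)F_j(x).$$
*The functions $\chi_j\in C_c^\infty((0,1))$ have disjoint supports. Each $F_j\in C^0(M)$ generates a flow that is conjugate in $\mathrm{Aut}(M,\xi)$ to a smooth contact flow.*

*If $\Phi$ has a topological Hamiltonian $H$, one can also require $\|F-H\|_{(1,\infty)}<\varepsilon$.*

In particular,
$$\mathrm{Homeo}(M,\xi)=\{\phi_1:\Phi\in\mathcal P\}.$$
So condition (3) can be deleted from the definition of a contact homeomorphism. The regularity of $t\mapsto F_t\in C^0(M)$ on $[0,1]$ also improves from continuous to smooth.

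**Theorem B.** *Let $G$ be $\mathrm{Homeo}(M,\xi)$ or $\overline{\mathrm{Cont}_0}$.*

1. *For every open cover of $M$, the group $G$ is generated by its elements supported in members of the cover.*
2. *Every nontrivial subgroup of $\mathrm{Homeo}(M)$ normalized by $G$ contains $G$. In particular, $G$ is simple.*

**Theorem C.** *In the $C^0$-topology, the groups $\mathrm{Cont}$, $\mathrm{Cont}_0$, $\overline{\mathrm{Cont}}$ and $\overline{\mathrm{Cont}_0}$ are locally contractible. The group $\overline{\mathrm{Cont}_0}$ is open in $\overline{\mathrm{Cont}}$ and is its identity component.*

For closed manifolds, these theorems answer the three questions above. The symplectic analogues of Theorems A and B(2) are false. Infinite twists of the disc are endpoints of uniform limits of Hamiltonian isotopies, but are not hameomorphisms [CHS]. The group $\mathrm{Hameo}(S^2)$ is not perfect [CHMSS].

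The paths in Theorem C are only $C^0$-continuous at their final point, so we do not claim that $C^0$-small contactomorphisms are smoothly isotopic to the identity. We also do not decide whether $\mathrm{Homeo}(M,\xi)$ is the whole identity component of $\mathrm{Aut}(M,\xi)$.

### Method

The main new tool is Proposition 3.1. It replaces a map near the identity by a patchwork of rescaled copies of itself, at an arbitrarily small and variable scale, with estimates independent of that scale. The patching uses a partition of unity with values in a free group. It is in the spirit of Edwards' wrapping construction [EK, Si] and Mather's rolling-up operator [Ma]. Theorem C is a contact version of the theorem of Černavskii [Če] and Edwards–Kirby [EK].

Section 5 adapts Tsuboi's method of subdividing an isotopy and distributing the pieces over disjoint balls [Ts1, Ts2]. Section 7 uses the classical commutator argument of Anderson and Epstein [An, Ep].

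## 2. Conventions

We write $[a,b]=aba^{-1}b^{-1}$. Conformal factors satisfy $h_{\phi\psi}=h_\phi\circ\psi+h_\psi$. For a smooth isotopy with Hamiltonian $H$,
$$h_t=\int_0^t dH_s(R_\alpha)\circ\phi_s\,ds, \tag{2.1}$$
where $R_\alpha$ is the Reeb field.

For $g\in\mathrm{Aut}(M,\xi)$ and $\Phi\in\mathcal P$, put
$$|g|=\max_x d(gx,x)+\max|h_g|,\qquad |\Phi|=\max_t|\phi_t|.$$
These sizes are subadditive and invariant under inversion. Both groups carry the topology of uniform convergence of maps and conformal factors. Both are Polish groups: $\mathrm{Aut}(M,\xi)$ is a closed subgroup of $\mathrm{Homeo}(M)\ltimes C^0(M)$, and $\mathcal P$ is a closed subgroup of its group of continuous paths.

Let $\mathbb H=\mathbb R^{2n}\times\mathbb R$ be the Heisenberg group, with
$$(w,z)(w',z')=\bigl(w+w',\,z+z'+\tfrac12\omega(w,w')\bigr),\qquad \alpha_0=dz-\tfrac12\omega(w,dw).$$
The form $\alpha_0$ is left invariant. The dilations $D_\lambda(w,z)=(\lambda w,\lambda^2z)$ are automorphisms, and they multiply $\alpha_0$ by $\lambda^2$.

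Let $\rho$ be the left invariant Korányi metric, given by $\rho(0,(w,z))=(|w|^4+16z^2)^{1/4}$. It is multiplied by $\lambda$ under $D_\lambda$. Its open balls $B(x,t)$ are convex, and we write $B_t=B(0,t)$. The maps
$$E_{x,r}(y)=x\cdot D_r y$$
are affine and have constant conformal factor. On bounded sets, the Euclidean distance satisfies $|x-y|\le C\rho(x,y)$ and $\rho(x,y)\le C|x-y|^{1/2}$. All $C^j$-norms are Euclidean.

A *ball of radius $\ell$* in $M$ is an embedding $\iota:B_{100}\to M$ with $\iota^*\alpha=\ell^2\alpha_0$. Its *core* is $\iota(B_1)$. By Darboux's theorem for contact forms, every point is the centre of arbitrarily small balls.

## 3. The shrinking operator

Fix $R>0$ and identify $B_{R+100}$ with an open subset of $M$, by a chart in which $\alpha$ is a positive constant multiple of $\alpha_0$.

A *scale function* is a $\frac1{100}$-Lipschitz function $r:(\mathbb H,\rho)\to[0,1]$ that equals $1$ outside $B_R$. Scale functions carry the uniform topology. Let $\mathcal U_\delta$ be the open set of $\phi\in\mathrm{Homeo}(M)$ such that $\phi$ and $\phi^{-1}$ move each point of $\overline{B}_{R+80}$ by $\rho$-distance less than $\delta$.

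**Proposition 3.1.** *There are constants $\delta_0,C>0$, depending only on $n$, and a continuous map*
$$(r,\phi)\longmapsto P_r\phi\in\mathrm{Homeo}(M),$$
*defined for scale functions $r$ and $\phi\in\mathcal U_{\delta_0}$. For $\delta\le\delta_0$ and $\phi\in\mathcal U_\delta$, it has the following properties.*

**(a)** *$P_r\phi=\phi$ outside $B_{R+10}$. If $r\equiv1$, this holds everywhere.*

**(b)** *For $x\in B_{R+30}$, we have $\rho(P_r\phi(x),x)\le C\sqrt\delta\,r(x)\le r(x)/1000$.*

**(c)** *If $x\in B_{R+30}$ and $\phi$ is the identity on $B(x,50)$, then $P_r\phi$ is the identity near $x$.*

**(d)** *If $r>0$ everywhere and $\phi\in\mathrm{Cont}$, then $P_r\phi\in\mathrm{Cont}$ and*
$$\max|h_{P_r\phi}|\le C(\max|h_\phi|+\delta).$$
*On such pairs $(r,\phi)$, the map $P$ is also continuous for the $C^\infty$-topology on $\mathrm{Cont}$.*

**(e)** *If $r>0$ everywhere and $(\phi_t)$ is a smooth contact isotopy in $\mathcal U_{\delta_0}$, then $(P_r\phi_t)$ is a smooth contact isotopy. For $x\in B_R$, consider the map*
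$$(t,y)\longmapsto E_{x,r(x)}^{-1}\circ P_r\phi_t\circ E_{x,r(x)}(y)\qquad\text{on }[0,1]\times B_{1/100}.$$
*Its derivatives of each order, and the inverse of its spatial differential, have bounds that depend on $(\phi_t)$ but not on $r$ or $x$.*

**Proof.** Unless stated otherwise, constants depend only on $n$ and on the order of differentiation.

### Step 1. A cover adapted to $r$

Fix a maximal $1$-separated set $\Gamma\subset\mathbb H$. An *index* is a pair $v=(k,s)$ with $k\in\mathbb Z_{\ge0}$ and $s\in D_{2^{-k}}\Gamma$. Write $r_v=2^{-k}$ and $s_v=s$. Fix a total order on the indices.

Fix two smooth $[0,1]$-valued functions: $u$, supported in $B_4$ and equal to $1$ on $B_3$, and $\chi$, supported in $(\frac12,2)$ and equal to $1$ on $[\frac23,\frac32]$. Put
$$u_v=\chi\bigl(r(s_v)/r_v\bigr)\cdot u\circ E_{s_v,r_v}^{-1}.$$

Let $r(x)>0$, and abbreviate $r_x=r(x)$. Call $v$ *active at $x$* if $u_v\not\equiv0$ on $B(x,r_x)$. For such $v$,
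$$\rho(x,s_v)<r_x+4r_v<r_x+8r(s_v)\le9r_x+0.08\,\rho(x,s_v).$$
Hence $\rho(x,s_v)<9.8r_x$ and $0.45r_x<r_v<2.2r_x$. So the active indices lie in
$$I(x)=\{v:\rho(x,s_v)<9.9r_x,\ \ 0.4r_x<r_v<2.5r_x\}.$$
By volume comparison, $|I(x)|\le\nu$ for a constant $\nu$.

Choose $k\ge0$ with $2^{-1/2}\le2^kr_x\le2^{1/2}$, and then an index $v_0=(k,s)$ with $\rho(x,s)<2^{-k}$. We have $r(s)/r_{v_0}\in(\frac23,\frac32)$ and $B(x,r_x)\subset B(s,3r_{v_0})$. Therefore
$$u_{v_0}\equiv1\quad\text{on }B(x,r_x). \tag{3.1}$$

### Step 2. A partition of unity in a free group

Let $\mathsf F(X)$ be the free group on letters $[a]$, $a\in X$. For $w\in\mathsf F(X)$ and $w'\in\mathsf F(Y)$, define $w\times w'\in\mathsf F(X\times Y)$ as the image of $w'$ under the homomorphism
$$[b]\longmapsto (i_b)_*w,\qquad\text{where } i_b(a)=(a,b).$$
This product is natural under maps of $X$ and of $Y$. It multiplies exponent sums, and it multiplies the lengths of representing words. We bracket iterated products from the left. By naturality, a factor equal to a single letter $[c]$ just inserts the coordinate $c$ into every letter of the product of the other factors.

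Let $m$ be a large integer, to be fixed in Step 3. For a smooth function $f$ on an open set $V$, define
$$\mathsf w(f)=\Bigl[\frac fm\Bigr]\prod_{l=1}^{m-1}\left(\Bigl[\frac lm\Bigr]^{-1}\Bigl[\frac{l+f}m\Bigr]\right)\in\mathsf F(C^\infty(V)),$$
with $l$ increasing from left to right. Cancellation gives
$$\mathsf w(0)=[0],\qquad \mathsf w(1)=[1]. \tag{3.2}$$

For nonempty open $V\subset B(x,r_x)$, let $W(V)$ be the ordered $\times$-product of the elements $\mathsf w(u_v|_V)$. Here $v$ runs over any finite set containing all indices with $u_v|_V\not\equiv0$. We regard the letters as families $a=(a_v)$ of functions on $V$, with all remaining coordinates equal to zero. By (3.2), $W(V)$ does not depend on the finite set, and hence does not depend on $x$. By naturality,
$$W(V)|_{V'}=W(V')\qquad\text{for }V'\subset V. \tag{3.3}$$

Call a letter $a$ on $B(x,r_x)$ *admissible at $x$* if:

- each $a_v$ has values in $[0,1]$ and is either a constant or a constant plus $u_v/m$;
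- some $a_v$ is identically $1$;
- $a_v=0$ unless $\rho(x,s_v)<10r_x$ and $r_x/3<r_v<3r_x$.

Take the product over $I(x)$, and use (3.1) and (3.2) to replace the factor at $v_0$ by $[1]$. This shows that $W(B(x,r_x))$ is represented by a word in admissible letters, of exponent sum $1$ and of length at most
$$\Lambda=(2m)^\nu .$$
We call any such representative an *admissible word*. The purpose of the construction is that every letter is within $O(1/m)$ of a constant.

### Step 3. From letters to contact embeddings

For an admissible letter $a$, define functions on $B(x,r_x)$ by
$$s_a=\frac{\sum a_vs_v}{\sum a_v},\qquad r_a=\frac{\sum a_vr_v}{\sum a_v},\qquad Z_a(y)=s_a(y)\cdot D_{1/r_a(y)}\bigl(s_a(y)^{-1}y\bigr).$$
The first average is taken in $\mathbb R^{2n+1}$.

We use *normalized coordinates*: $E=E_{x,r_x}$ in the source, and left translation by $x$ in the target. Put $\sigma=E^{-1}\circ s_a\circ E$ and $\tau=(r_a\circ E)/r_x$. Then $Z_a$ becomes
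$$\widetilde Z_a(y)=D_{r_x}\sigma(y)\cdot D_{1/\tau(y)}\bigl(\sigma(y)^{-1}y\bigr),\qquad y\in B_1. \tag{3.4}$$
By convexity, $\sigma$ has values in $B_{10}$ and $\tau$ has values in $(\frac13,3)$. Thus $\widetilde Z_a(B_1)\subset B_{43}$.

The relevant functions $u_v\circ E$ have uniformly bounded $C^j$-norms. There are boundedly many of them, and $\sum a_v\ge1$. So $\sigma$ and $\tau$ are within $C_j/m$ of constants in $C^j(B_1)$, with $C_j$ independent of $m$.

Replacing $\sigma,\tau$ in (3.4) by $\sigma(0),\tau(0)$ gives an affine contactomorphism $L$. It belongs to a fixed compact set of invertible affine maps, because $r_x\in[0,1]$. We obtain
$$\|\widetilde Z_a-L\|_{C^j(B_1)}\le C_j/m. \tag{3.5}$$

We correct $Z_a$ by Gray's method [Ge, §2.2]. Put
$$\beta=\frac{Z_a^*\alpha_0}{(Z_a^*\alpha_0)(\partial_z)},\qquad \beta_t=(1-t)\alpha_0+t\beta .$$
Let $Y_t\in\ker\beta_t$ be determined by $i_{Y_t}d\beta_t=-\dot\beta_t$ on $\ker\beta_t$. Let $g_t$ be its flow, and set $G_a=Z_a\circ g_1$.

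The same construction applied to $\widetilde Z_a$ gives the forms $r_x^{-2}E^*\beta_t$. It therefore gives the same flow, written in normalized coordinates. By (3.5), these forms are $\alpha_0+O(1/m)$ and the vector fields are $O(1/m)$, in each $C^j$-norm.

We can therefore **fix $m$, depending only on $n$**, so that the following hold in normalized coordinates.

- The flow $g_t$ is defined on $B_{0.9}$ for $0\le t\le1$ and moves points by $\rho$-distance less than $0.01$.
- $\widetilde G_a:B_{0.9}\to B_{43}$ is a coorientation preserving contact embedding. It is uniformly bi-Lipschitz for the Euclidean metric, and it and its inverse have uniformly bounded derivatives of each order.
- The image of $\widetilde G_a$ contains a Euclidean neighbourhood of $\widetilde G_a(B_{0.8})$ of uniform size.

The last two statements follow from the closeness of $\widetilde G_a$ to $L$ on a convex set and from the inverse function theorem. Note also that $Y_t(y)$ depends only on the germ of $a$ at $y$.

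### Step 4. Evaluating words

Let $x\in B_{R+30}$ with $r_x>0$, and let $\phi\in\mathcal U_\delta$. Substitute
$$[a]^{\pm1}\longmapsto \phi_a^{\pm}=G_a^{-1}\phi^{\pm1}G_a .$$
For small $\delta$, these maps are defined on $B(x,0.8r_x)$. In normalized coordinates they move points by Euclidean distance at most $C\delta$. Hence they move points by $\rho$-distance at most $C\sqrt\delta\,r_x$.

Choose $\delta_0<1$ so small that all this holds and $\Lambda C\sqrt{\delta_0}\le1/1000$. An admissible word then evaluates, by composition, to an open embedding
$$\psi_x:B(x,r_x/2)\to\mathbb H,\qquad \rho(\psi_x(y),y)\le\Lambda C\sqrt\delta\,r_x. \tag{3.6}$$
Cancelling adjacent inverse letters does not change the result. So $\psi_x$ is independent of the admissible word.

We claim that
$$\psi_{x'}=\psi_x\ \text{ on }B(x,r_x/4)\qquad\text{if }x'\in B_{R+30}\cap B(x,r_x/100). \tag{3.7}$$
Indeed, $|r_{x'}-r_x|\le10^{-4}r_x$, so $V=B(x,0.95r_x)$ lies in $B(x',r_{x'})$. Suppose two letters $a,b$, each admissible at $x$ or at $x'$, agree on $V$. Their Gray vector fields then agree on $V$, and so $G_a=G_b$ on $B(x,0.85r_x)$. This map is injective, so $\phi_a^\pm=\phi_b^\pm$ on $B(x,0.6r_x)$.

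Thus, without changing the evaluations on $B(x,r_x/4)$, we may restrict both words to $V$ and then reduce them. By (3.3), the reduced words coincide. This proves (3.7).

For $x\in B_{R+30}$, define
$$P_r\phi(x)=\begin{cases}\psi_x(x)&\text{if }r_x>0,\\ x&\text{if }r_x=0.\end{cases}$$
By (3.7), when $r_x>0$,
$$P_r\phi=\psi_x\quad\text{on }B(x,r_x/100)\cap B_{R+30}. \tag{3.8}$$

Suppose $r\equiv1$ on $B(x,10)$. Then all active indices have $r_v=1$. In the word formed from these indices, every $Z_a$, and hence every $G_a$, is the identity. The exponent sum is $1$, so $\psi_x=\phi$. We can therefore extend $P_r\phi$ by $\phi$ to all of $M$, and (a) holds.

Property (b) follows from (3.6). Property (c) holds because the maps $G_a$ used at a point $x'$ have image in $B(x',43)$.

### Step 5. $P_r\phi$ is a homeomorphism

Continuity follows from (3.8) where $r>0$, and from (b) at the zeros of $r$.

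Suppose $P_r\phi(x)=P_r\phi(y)$. If both points lie outside $B_{R+10}$, then $x=y$ by (a). Otherwise both lie in $B_{R+30}$, by (a), (b) and the bound on $\phi^{-1}$. We may assume $r_y\le r_x$. Then (b) gives $\rho(x,y)\le r_x/500$. If $r_x=0$, then $x=y$. If $r_x>0$, then $x=y$ by (3.8) and injectivity of $\psi_x$.

A continuous injection of a closed connected manifold into itself is a homeomorphism, by invariance of domain.

### Step 6. Continuity of $P$, and the smooth properties

Fix $r$, and a point $x$ with $r_x>0$. The inequalities in Steps 1 and 2 have room to spare. So for all scale functions $r'$ near $r$, the same set $I(x)$ and the same index $v_0$ produce an admissible word at $x$. Its letters depend $C^\infty$-continuously on $r'$, through the numbers $\chi(r'(s_v)/r_v)$.

By (3.8), the restriction of $P_{r'}\phi$ to a fixed neighbourhood of $x$ depends continuously on $(r',\phi)$. This holds in the $C^0$-topology, and also in the $C^\infty$-topology for smooth $\phi$. Where $r$ is small, (b) makes all the maps $P_{r'}\phi$ uniformly close to the identity. Compactness now gives both continuity assertions.

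If $\phi\in\mathrm{Cont}$ and $r>0$, then (3.8) shows that $P_r\phi$ is locally a composition of contact embeddings. Hence it lies in $\mathrm{Cont}$. From $G_a\phi_a^\pm=\phi^{\pm1}G_a$ we get
$$h_{\phi_a^\pm}=h_{\phi^{\pm1}}\circ G_a+h_{G_a}-h_{G_a}\circ\phi_a^\pm .$$
In normalized coordinates, $h_{G_a}$ has a uniformly bounded derivative. So $|h_{\phi_a^\pm}|\le\max|h_\phi|+C\delta$. Adding at most $\Lambda$ such terms proves (d).

Finally, the map in (e) is a composition of at most $\Lambda$ maps
$$\widetilde G_a^{-1}\circ\bigl(y\mapsto x^{-1}\phi_t^{\pm1}(xy)\bigr)\circ\widetilde G_a .$$
The middle factors satisfy the required bounds uniformly in $x\in B_R$, by compactness. The outer factors satisfy them by Step 3. This proves (e). ∎

## 4. Local contractibility and fragmentation

### Making a hole

Let $\iota$ be a ball in $M$ and let $\eta>0$. Apply Proposition 3.1 in the chart $\iota\circ D_{1/\lambda}$, with $\lambda\ge100$ large and $R=4\lambda$. For $\kappa\in[0,1]$, use the scale function
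$$r^\kappa(x)=\max\Bigl\{\kappa,\ \min\bigl\{1,\ \rho(0,x)/\lambda-3\bigr\}\Bigr\},$$
and write $P^\kappa=P_{r^\kappa}$. For $\phi$ near the identity we obtain:

- **(H1)** $P^\kappa\phi=\phi$ outside $\iota(B_{4.1})$, and $P^1\phi=\phi$.
- **(H2)** $P^0\phi$ is the identity on $\iota(B_3)$.
- **(H3)** If $\phi$ is the identity on the $d$-ball of radius $\eta$ about $p$, then $P^\kappa\phi$ is the identity near $p$.

Property (H3) follows from (a) and (c) once $\lambda$ is large enough.

The map $P^0\phi$ need not be smooth. For isotopies, however, we can make a smooth hole.

**Lemma 4.1.** *Given $\iota$, $\eta$ and $\varepsilon>0$, there is $\delta>0$ with the following property. For every smooth contact isotopy $\Phi$ with $|\Phi|<\delta$, there is a smooth contact isotopy $\Theta$ with $|\Theta|<\varepsilon$ such that:*

- *$\Theta=\Phi$ outside $\iota(B_{4.1})$;*
- *$\Theta$ is the identity on $\iota(B_2)$;*
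- *$\Theta$ is the identity near $p$ whenever $\Phi$ is the identity on the $\eta$-ball about $p$.*

**Proof.** By (a), (b) and (d), we can choose $\delta$ so that $\Psi=(P^\kappa\phi_t)$ has $|\Psi|<\varepsilon/2$ for every $\kappa>0$. Now fix $\Phi$. We shall choose $\kappa$ depending on $\Phi$.

Fix a smooth $\gamma:M\to[0,1]$ that vanishes on $\iota(B_2)$ and equals $1$ outside $S=\iota(\overline B_{2.5})$. Let $H$ be the Hamiltonian of $\Psi=(\psi_t)$. Let $\Theta=(\theta_t)$ be generated by
$$K(t,y)=\gamma(y)\,H\bigl(\gamma(y)t,\,y\bigr).$$
The second and third properties hold because $K$ vanishes on the open sets concerned.

Work in the dilated chart. By (b) and the Lipschitz bound on $r^\kappa$, the map $\psi_t^{-1}$ moves each $y\in B_R$ by at most $r^\kappa(y)/999$. So if $x$ is not within $\rho$-distance $\kappa$ of $S$, its $\Psi$-trajectory avoids $S$. At such points $\Theta$ and $\Psi$ agree, as do their conformal factors. This gives the first property.

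Now let $\rho(x,S)\le\kappa$, so that $r^\kappa=\kappa$ on $B(x,\kappa)$. Use the coordinates $E_{x,\kappa}$ and the form $\alpha_0$. This multiplies $H$ and $K$ by the same constant, so the formula relating them is unchanged. By (e), $H$ is now bounded in each $C^j$-norm on $[0,1]\times B_{1/200}$, independently of $\kappa$ and $x$. The $\Psi$-trajectory of the origin stays in $\overline B_{1/1000}$.

Put $c=\gamma(x)$. In these coordinates $\gamma=c+O(\kappa)$ in $C^1$. Therefore
$$K_t=cH_{ct}+O(\kappa)\quad\text{in }C^1(B_{1/200}).$$
The Hamiltonian $cH_{ct}$ generates $\psi_{ct}$, and a contact vector field depends linearly on the $1$-jet of its Hamiltonian. By Gronwall's inequality, $\theta_t(0)$ and $\psi_{ct}(0)$ differ by $O(\kappa)$. By (2.1), so do the conformal factors at $0$.

These estimates are uniform in $x$ and $t$. Hence $|\Theta|\le|\Psi|+o(1)$ as $\kappa\to0$. ∎

### Iterating over a cover

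Let $\iota_1,\dots,\iota_N$ be balls whose cores cover $M$. Choose $\eta$ so that $N\eta$ is less than the distance from $\iota_j(\overline B_1)$ to $M\setminus\iota_j(B_2)$ for every $j$. Let $P_j^\kappa$ be the corresponding operators.

For a homeomorphism $\phi$ near the identity, put $\theta_0=\phi$ and $\theta_j=P_j^0\theta_{j-1}$. Let $O_j$ be the interior of the fixed set of $\theta_j$. By (H2), $O_j\supset\iota_j(B_2)$. By (H3), $O_j$ contains every point whose $\eta$-ball lies in $O_{j-1}$. So $O_N$ contains every core, and we obtain
$$\theta_N=\mathrm{id},\qquad \phi=(\theta_0\theta_1^{-1})(\theta_1\theta_2^{-1})\cdots(\theta_{N-1}\theta_N^{-1}). \tag{4.1}$$
By (H1), the $j$-th factor is supported in $\iota_j(B_5)$ when $\phi$ is close enough to the identity.

**Proof of Theorem C.** On a small open neighbourhood $\mathcal U$ of the identity in $\mathrm{Homeo}(M)$, define
$$c_\kappa(\phi)=P_N^\kappa\cdots P_1^\kappa\phi,\qquad 0\le\kappa\le1 .$$
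This is jointly continuous. It satisfies $c_1(\phi)=\phi$, $c_0(\phi)=\mathrm{id}$ and $c_\kappa(\mathrm{id})=\mathrm{id}$. By compactness of $[0,1]$, it contracts a sufficiently small neighbourhood of the identity within any prescribed one.

If $\phi\in\mathrm{Cont}$, then by (d), $\kappa\mapsto c_\kappa(\phi)$ is a $C^\infty$-continuous path in $\mathrm{Cont}$ for $\kappa>0$. So the contraction preserves $\mathrm{Cont}$ and $\mathrm{Cont}_0$. By continuity it preserves their closures. All four groups are therefore locally contractible.

For $\phi\in\mathrm{Cont}\cap\mathcal U$, the maps $\phi\,c_\kappa(\phi)^{-1}$ with $\kappa>0$ lie in $\mathrm{Cont}_0$, and they tend to $\phi$ as $\kappa\to0$. Hence $\overline{\mathrm{Cont}}\cap\mathcal U\subset\overline{\mathrm{Cont}_0}$. The connected subgroup $\overline{\mathrm{Cont}_0}$ is thus open in $\overline{\mathrm{Cont}}$, so it is the identity component. ∎

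Using Lemma 4.1 in place of $P_j^0$ in the derivation of (4.1) gives the following.

**Proposition 4.2.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Every smooth contact isotopy $\Phi$ with $|\Phi|<\delta$ is a product $\Phi_1\cdots\Phi_N$ of smooth contact isotopies, where $\Phi_j$ is supported in $\iota_j(B_5)$ and $|\Phi_j|<\varepsilon$.*

This decomposition need not depend continuously on $\Phi$, so we pass to limits by a category argument. For a ball $\iota$, let $\mathcal P_\iota$ be the closure in $\mathcal P$ of the group of smooth contact isotopies supported in $\iota(\overline B_6)$.

**Proposition 4.3.** *For every $\varepsilon>0$, each $\Phi\in\mathcal P$ sufficiently close to the identity can be written as*
$$\Phi=\Phi_N'\cdots\Phi_1'\,\Phi_1\cdots\Phi_N,\qquad \Phi_j,\Phi_j'\in\mathcal P_{\iota_j},\quad |\Phi_j|,|\Phi_j'|<\varepsilon .$$

**Proof.** We may assume that $N\varepsilon$ is less than the distance from $\iota_j(\overline B_5)$ to $M\setminus\iota_j(B_6)$ for every $j$. Let $X$ be the Polish space of tuples $(\Phi_j)\in\prod_j\mathcal P_{\iota_j}$ with all $|\Phi_j|<\varepsilon$. Let $\pi:X\to\mathcal P$ be the product map.

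We claim that $\overline{\pi(O)}$ has nonempty interior for every nonempty open $O\subset X$. Choose a smooth tuple $(\Phi_j)\in O$, and put $\Pi_j=\Phi_{j+1}\cdots\Phi_N$, with $\Pi_N=\mathrm{id}$. Given a small smooth isotopy $\Psi$, write $\Psi=\Psi_1\cdots\Psi_N$ by Proposition 4.2, and set
$$\widehat\Phi_j=\Phi_j\,\Pi_j\Psi_j\Pi_j^{-1}=\Pi_{j-1}\Psi_j\Pi_j^{-1}.$$
Since $\Pi_j$ moves points by less than $N\varepsilon$, we have $\widehat\Phi_j\in\mathcal P_{\iota_j}$. If $\Psi$ is small enough, then $(\widehat\Phi_j)\in O$. The product of this tuple is $\Pi_0\Psi$. Smooth isotopies are dense in $\mathcal P$, so the claim follows.

By the claim, the preimage under $\pi$ of a closed nowhere dense set is nowhere dense. By Baire's theorem, $A=\pi(X)$ is nonmeagre. It is analytic, and so has the Baire property [Ke, Theorem 21.6]. Pettis' theorem [Ke, Theorem 9.9] says that for a nonmeagre set $A$ with the Baire property in a topological group, $A^{-1}A$ is a neighbourhood of the identity. This is the assertion. ∎

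## 5. Two commutators

Put $\mathcal G=\{\phi_1:\Phi\in\mathcal P\}$. This is a subgroup of $\mathrm{Aut}(M,\xi)$ containing $\mathrm{Homeo}(M,\xi)$.

Fix a unit vector $e\in\mathbb R^{2n}$, and let $p_0=(15e,0)$ and $p_1=(-15e,0)$. For $i=0,1$, the contact flow
$$y\longmapsto p_i\cdot D_{10^{-s}}(p_i^{-1}y)$$
keeps $B_{30}$ inside $B_{60}$ for $s\ge0$. Its time-one map sends $B_{30}$ into $B(p_i,4.5)$. The sets $B(p_0,4.5)$, $B(p_1,4.5)$ and $\overline B_6$ are pairwise disjoint subsets of $B_{30}$.

Cut off the two Hamiltonians outside $B_{60}$, once and for all, so that they are supported in $B_{70}$. Transport them to $M$ by a ball $\iota$ of radius $\ell$. We obtain autonomous Hamiltonians $K_0,K_1$ on $M$ with
$$\max|K_i|\le C\ell^2, \tag{5.1}$$
where $C$ depends only on $n$. Let $A_0,A_1$ be their time-one maps. On $\iota(B_{30})$, these maps contract $\rho$ by the factor $10$ and have constant conformal factor.

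**Lemma 5.1.** *For $\Phi\in\mathcal P_\iota$ there are $U_0,U_1\in\mathcal G$, supported in $\iota(\overline B_{30})$, with*
$$\phi_1=[A_1,U_1^{-1}]\,[U_0,A_0].$$
*Moreover, $|U_0|,|U_1|\to0$ as $|\Phi|\to0$.*

**Proof.** Index the dyadic intervals by binary words $w$. Thus $J_\emptyset=[0,1]$, and $J_{w0},J_{w1}$ are the left and right halves of $J_w$. If $J_w=[s,s']$, let $\Phi_w\in\mathcal P_\iota$ be the isotopy
$$t\longmapsto\phi_{s+t(s'-s)}\phi_s^{-1},$$
and let $g_w$ be its endpoint. Then $g_\emptyset=\phi_1$ and $g_w=g_{w1}g_{w0}$.

Put $S_\emptyset=\mathrm{id}$ and $S_{wi}=A_iS_w$. The disjointness noted above shows that the sets $S_w\iota(\overline B_6)$ are pairwise disjoint. Their diameters tend to zero as the length of $w$ grows. Define
$$U=\prod_wS_wg_wS_w^{-1},\qquad U_i=\prod_wS_wg_{wi}S_w^{-1}\quad(i=0,1).$$

Consider the product of isotopies $\prod_wS_w\Phi_{wi}S_w^{-1}$. Since $S_w$ has constant conformal factor on $\iota(B_{30})$, the conformal factor of the $w$-th term is bounded by
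$$\max_{t,t'\in J_{wi}}\ \max_M|h_t-h_{t'}|.$$
By uniform continuity of $h$, this tends to zero as the length of $w$ grows. The supports are disjoint and shrinking, so the product converges in $\mathcal P$. Hence $U_i\in\mathcal G$.

The conformal factor of $U_i$ is at most $2\max|h|$ in absolute value. Its $\rho$-displacement is at most twice the maximal $\rho$-displacement of $\Phi$. So $|U_i|\to0$ as $|\Phi|\to0$.

The relations $g_w=g_{w1}g_{w0}$ give $U=U_1U_0$. Sorting the words by their last letter gives
$$U=(A_1U_1A_1^{-1})\,\phi_1\,(A_0U_0A_0^{-1}).$$
Solving for $\phi_1$ proves the formula. ∎

## 6. Proof of Theorem A

Let $A^s$ be the flow of a smooth autonomous Hamiltonian $K$, and let $g\in\mathrm{Aut}(M,\xi)$. The flow $gA^sg^{-1}$ has the continuous autonomous Hamiltonian $(e^{h_g}K)\circ g^{-1}$.

Take finitely many such flows $b_j^s$, with Hamiltonians $F_j$. Take smooth functions $\chi_j\ge0$ supported in successive disjoint compact subintervals of $(0,1)$, and put $\zeta_j(t)=\int_0^t\chi_j$. We call the isotopy
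$$\psi_t=b_q^{\zeta_q(t)}\cdots b_1^{\zeta_1(t)}$$
*polygonal*.

A polygonal isotopy belongs to a continuous contact dynamical system with Hamiltonian $F=\sum\chi_jF_j$. Indeed, replace each conjugating map $g$ by smooth approximations in $\mathrm{Aut}(M,\xi)$. The resulting smooth isotopies, conformal factors and Hamiltonians all converge uniformly.

Call $\int_0^1\max|F_t|\,dt$ the *length* of the isotopy. Polygonal isotopies can be concatenated by right translation and rescaling of time. Under concatenation, lengths add and sizes are subadditive. The reversed isotopy $\psi_{1-t}\psi_1^{-1}$ is polygonal, with the same length and at most twice the size.

**Proposition 6.1.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $\Phi\in\mathcal P$ and $|\Phi|<\delta$, then $\phi_1$ is the endpoint of a polygonal isotopy whose size and length are both less than $\varepsilon$.*

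**Proof.** There is an integer $k$ such that, for all small $\ell$, the manifold $M$ is covered by the cores of finitely many balls of radius $\ell$ that fall into $k$ families of pairwise disjoint balls. To see this, fix finitely many Darboux charts for $\alpha$, and compact subsets of them that cover $M$. In each compact subset, take a maximal $\ell$-separated set of centres. By volume comparison, each centre has boundedly many others from the same chart within distance $200\ell$. Colour the centres greedily, using different colours for different charts.

Fix $\ell$ with $12kC\ell^2<\varepsilon$, where $C$ is the constant in (5.1). Order the balls family by family. Apply Proposition 4.3, and then apply Lemma 5.1 to each factor. Commutators supported in disjoint balls combine into a single commutator. So $\phi_1$ is a product of $4k$ elements of the form $[A^1,U]^{\pm1}$, where:

- $A^s$ is the flow of a smooth autonomous Hamiltonian $K$ that is independent of $\Phi$ and satisfies $\max|K|\le C\ell^2$;
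- $|U|$ is as small as we wish if $\delta$ is small.

It remains to join the identity to $[A^1,U]$ by a polygonal isotopy of length at most $3C\ell^2$ and of arbitrarily small size.

Put $U_s=A^sUA^{-s}$. For any $\tau$,
$$[A^{s+\tau},U]=A^\tau\,\bigl(U_sA^{-\tau}U_s^{-1}\bigr)\,[A^s,U].$$
Take $\tau=1/q$ for an integer $q$, and use this identity for $s=0,\tau,\dots,1-\tau$. It gives a polygonal isotopy from the identity to $[A^1,U]$, made of $2q$ flow segments, each run for time $\tau$. Its length is at most
$$\bigl(1+\max_{0\le s\le1} e^{|U_s|}\bigr)\max|K|.$$
This is at most $3C\ell^2$ when $|U|$ is small.

For $U=\mathrm{id}$, the isotopy passes only through the maps $A^{-\sigma}$ with $0\le\sigma\le\tau$. Its size is therefore as small as we wish when $q$ is large. Fix such a $q$. By continuity of the group operations, the size stays small for all $U$ sufficiently close to the identity. ∎

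**Proof of Theorem A.** We first show that polygonal isotopies approximate any smooth contact isotopy in the sense of (1)–(3).

Let $H^0$ be its Hamiltonian. Let $\chi_j$ be supported in $(\frac{j-1}q,\frac jq)$ and sufficiently $L^1$-close to the indicator function of that interval. Then
$$\sum_{j=1}^q\chi_j(t)H^0_{j/q}\longrightarrow H^0\quad\text{in }L^1([0,1],C^2(M))$$
as $q\to\infty$. By Gronwall's inequality and (2.1), the isotopies and conformal factors converge uniformly.

Consequently, the given $\Phi\in\mathcal P$ is a limit in $\mathcal P$ of polygonal isotopies $\Psi^{(i)}$. If $\Phi$ has a topological Hamiltonian $H$, we can also make their Hamiltonians converge to $H$ in $L^{(1,\infty)}$.

Now $|\Phi(\Psi^{(i)})^{-1}|\to0$. For large $i$, Proposition 6.1 gives polygonal isotopies $\Theta^{(i)}$ with endpoints $\phi_1(\psi_1^{(i)})^{-1}$, whose sizes and lengths tend to zero. Each $\Psi^{(i)}$ is constant on an interval $[1-\tau_i,1]$. Reparametrize $\Theta^{(i)}$ so that it moves only inside that interval. This changes neither its size nor its length.

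The product $\Theta^{(i)}\Psi^{(i)}$ is polygonal and has endpoint $\phi_1$. Its Hamiltonian is the sum of the two Hamiltonians. It converges to $\Phi$ in $\mathcal P$, and hence also in $\bar d$. If $H$ is given, the Hamiltonians converge to $H$ in $L^{(1,\infty)}$. Taking $i$ large proves the theorem. ∎

In particular, $\mathcal G=\mathrm{Homeo}(M,\xi)$.

## 7. Proof of Theorem B

Choose balls $\iota_1,\dots,\iota_N$, each contained in a member of the given cover, whose cores cover $M$.

**Generators of $\mathrm{Homeo}(M,\xi)=\mathcal G$.** By subdividing time, every element of $\mathcal G$ is a product of endpoints of arbitrarily small elements of $\mathcal P$. By Proposition 4.3, $\mathcal G$ is generated by endpoints of elements of the groups $\mathcal P_{\iota_j}$. This proves (1). By Lemma 5.1, each such generator is a product of two commutators of elements of $\mathcal G$ supported in $\iota_j(B_{70})$.

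**Generators of $\overline{\mathrm{Cont}_0}$.** This group is connected, so it is generated by any neighbourhood of the identity. Near the identity, the operators $P_j^\kappa$ with $\kappa>0$ preserve $\mathrm{Cont}_0$, by (d) and (H1). By continuity, $P_j^0$ preserves $\overline{\mathrm{Cont}_0}$. So (4.1) shows that $\overline{\mathrm{Cont}_0}$ is generated by its elements $\phi$ supported in the sets $\iota_j(B_5)$. This proves (1).

For such $\phi$, let $A_0$ be the map from Section 5 for the ball $\iota_j$. The product
$$U=\prod_{k\ge0}A_0^k\phi A_0^{-k}$$
has disjoint shrinking supports, so it converges in $\overline{\mathrm{Cont}_0}$. It satisfies $\phi=[U,A_0]$.

**Simplicity.** In both cases, $G$ is generated by commutators $[a,b]$ with $a,b\in G$ supported in a common set $\iota_j(B_{70})$.

Let $\mathcal N\subset\mathrm{Homeo}(M)$ be a nontrivial subgroup normalized by $G$. Choose $g\in\mathcal N$ and a nonempty open set $O$ with $g(O)\cap O=\emptyset$. If $a,b\in G$ are supported in $O$, then $ga^{-1}g^{-1}$ commutes with $b$. Hence
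$$[a,b]=[[a,g],b]\in\mathcal N .$$

Some element of $\mathrm{Cont}_0\subset G$ maps $\iota_j(\overline B_{70})$ into $O$. Indeed, $\mathrm{Cont}_0$ acts transitively on $M$, and a cut-off dilation shrinks $\iota_j(\overline B_{70})$ into any neighbourhood of $\iota_j(0)$. Conjugating by this element, we see that all the generating commutators lie in $\mathcal N$. Thus $G\subset\mathcal N$. ∎
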